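\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[capitalise]{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Fl}{\mathcal Fl}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\bo}{\mathfrak b}
\newcommand{\n}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\set}[2]{\left\{#1\,\middle\vert\,#2\right\}}

\begin{document}
\title[Characteristic Cycles and Quantum Cohomology]{Characteristic Cycles of Schubert Varieties and the Quantum Cohomology of their Langlands Duals}
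\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The characteristic cycle of the IC sheaf of a Schubert variety is a sum of conormal varieties.
We describe the multiplicities, for every Schubert variety of every semisimple group,
by the birational geometry of the Schubert varieties of the Langlands dual group.
They are the multiplicities of Soergel modules in a distinguished factor of the relative quantum cohomology of an arbitrary resolution.
For a Bott--Samelson resolution, one may use the generalized kernel of small quantum multiplication by the first Chern class.
As an application, wherever the dual Schubert variety has a crepant resolution, or more generally a smooth relative minimal model,
the multiplicities are those of the decomposition theorem.
\end{abstract}

\maketitle

Let $G$ be a complex semisimple group with opposite Borel subgroups $B,B^-$ and Weyl group $W$.
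Let $\Fl=G/B$, and let $\Fl^w=\overline{B^-wB/B}$ be the Schubert variety of codimension $\ell(w)$.
The characteristic cycle of its IC sheaf is a combination of conormal varieties; we write
\begin{equation}
\label{defM}
CC(IC(\Fl^u))=\sum_{w\geq u}m(u,w)\,[N^*\Fl^w],\qquad m(u,u)=1.
\end{equation}
The integers $m(u,w)$ compare the Kazhdan--Lusztig basis of $\mathbb Z[W]$ with the basis given by the components of the Steinberg variety \cite{KL80a,KT}.
They also govern the local Euler obstructions of Schubert varieties and the associated varieties of simple highest weight modules.

Kazhdan and Lusztig \cite{KL80a} conjectured that the cycle \eqref{defM} is irreducible in type A.
Kashiwara and Saito \cite{KS} found a counterexample, and Vilonen and Williamson \cite{VW} showed that torsion in intersection cohomology always produces one.
The multiplicities are known for special families:
Grassmannians \cite{BFL}, other cominuscule flag varieties \cite{BF,MS},
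and covexillary Schubert varieties, which Singh \cite{Si} reduced to Grassmannians by an open embedding.
The general problem, raised again in \cite{Si}, asks for a description of all the $m(u,w)$.
In this paper, we give one in terms of rational curves on resolutions of Schubert varieties of the Langlands dual group.

Let $\check G$ be the dual group, and let $X_w\subset\check G/\check B$ be the Schubert variety of \emph{dimension} $\ell(w)$.
Let $\pi:Y\to X_w$ be a resolution, by which we mean a birational morphism from a smooth projective variety.
In the big quantum product of $Y$, keep only the curves contracted by $\pi$, and take generic values of the parameters in a field $K$.
This gives a ring $QH(Y/X_w)$ with underlying space $H^*(Y)\otimes K$.
The classes of positive degree form a maximal ideal, but they need not be nilpotent.
We call the localization at this ideal the \emph{principal factor} $QH^\circ(Y/X_w)$.
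It is a module over $S=\Sym H^2(\check G/\check B)$, as are the Soergel modules $IH^*(X_u)$.
Our first result (\cref{thm:main}) is the following.

\begin{theorem}
\label{introMain}
For every $w\in W$ and every resolution $Y\to X_w$, there is an isomorphism of ungraded $S\otimes K$-modules
\[
QH^\circ(Y/X_w)\cong\bigoplus_{u\leq w}IH^*(X_u)^{\oplus m(u,w)}\otimes K.
\]
\end{theorem}

The Soergel modules are indecomposable and pairwise non-isomorphic, so this determines every $m(u,w)$.
For a Bott--Samelson resolution, a single operator in small quantum cohomology is enough (\cref{thm:BS,prop:kernel}).

\begin{theorem}
\label{introBS}
Let $Y\to X_w$ be a Bott--Samelson resolution,
and let $\kappa$ be small quantum multiplication by $c_1(Y)$, counting only contracted curves.
The generalized kernel of $\kappa$ is isomorphic to $\bigoplus_u IH^*(X_u)^{\oplus m(u,w)}\otimes K$ as an $S\otimes K$-module.
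\end{theorem}

The other local factors of $QH(Y/X_w)$ are caused by contracted curves on which the canonical class $K_Y$ is negative.
Where there are no such curves, quantum cohomology disappears from the statement (\cref{thm:nef}).

\begin{theorem}
\label{introNef}
Let $\pi:Y\to X_w$ be a $\check B$-equivariant resolution,
and let $d_u$ be the total number of shifts of $IC(X_u)$ occurring in $R\pi_*\C_Y$.
Then $m(u,w)\leq d_u$.
Equality holds if $K_Y$ is $\pi$-nef over a $\check B$-stable open neighborhood of the point $u\check B$.
\end{theorem}

For example, a crepant resolution of $X_w$ that is not small forces a reducible characteristic cycle in $\Fl$, and gives its multiplicity along $N^*\Fl^w$.
When the Bott--Samelson resolution is itself a relative minimal model, we obtain a closed formula in $\mathbb Z[W]$ (\cref{cor:hecke}).
This includes all cominuscule flag varieties, with a type-independent proof.
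At the other extreme, if $X_w$ has a small resolution, then $N^*\Fl^w$ occurs in no characteristic cycle but its own.
Singh \cite{Si} proved that a Schubert variety avoiding $3412$ has no extra components in its characteristic cycle.
Using his embedding, we deduce that the conormal variety of a Schubert variety avoiding $2143$ is never an extra component (\cref{cor:small}).
For general $w$, our answer is geometric; we do not obtain a positive combinatorial rule.

The reason for \cref{introMain} is mirror symmetry.
The multiplicity of a conormal variety in a characteristic cycle counts critical points of a generic function $\Phi$ on a transversal slice.
For $\Fl^w$, the slice is a Schubert cell of dimension $\ell(w)$.
We show that, after adding a Whittaker function, $\Phi$ is a mirror superpotential for a Bott--Samelson variety of $\check G$.
Removing the Whittaker term corresponds to discarding the curves that are not contracted.
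The critical points at the center of the slice then make up the principal factor.
Finally, the principal factor is unchanged by blow-ups, so it does not depend on the resolution.

Several of the ingredients are due to others.
Superpotentials built from Whittaker functions on open Richardson varieties go back to Rietsch \cite{Ri}.
They have been proposed as mirrors of Schubert varieties by Rietsch and Williams \cite{RW}, and by Li, Rietsch, and Yang \cite{LRY}.
We derive the mirror statement that we need from the toric mirror theorem \cite{Ir17,CCIT}.
The use of Iritani's blow-up formula \cite{Ir23} to extract birational invariants from factors of quantum cohomology is the idea behind the atoms of Katzarkov, Kontsevich, Pantev, and Yu \cite{KKPY};
the principal factor is a relative version.
Quantum products counting only contracted curves appear in \cite{Ir25},
and McBreen and Proudfoot \cite{MP} relate quantum cohomology to intersection cohomology for symplectic resolutions.
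In type A, a link between $N^*\Fl^w$ and the smoothness of $X_w$ was found by Lapid and M\'inguez \cite{LM}.
To our knowledge, no relation between the numbers $m(u,w)$ and Gromov--Witten invariants or minimal models of $X_w$ has appeared in the literature.

\section{Resolutions and the Principal Factor}
\label{sec:principal}
Cohomology has complex coefficients.
In this section, $X$ is any irreducible projective variety of dimension $n$, and $\pi:Y\to X$ is a resolution.

\subsection{Relative quantum cohomology}
We call an effective numerical curve class $d$ on $Y$ \emph{contracted} if $\pi_*d=0$.
Let $\tau=\sum\tau^j\phi_j$ be the general element of $H^{\mathrm{even}}(Y)$, written in a homogeneous basis.
Set $\deg Q^d=2c_1(Y)\cdot d$ and $\deg\tau^j=2-\deg\phi_j$.
Let $R_Y$ be the ring of finite sums of homogeneous power series in the $\tau^j$ and the $Q^d$, with $d$ contracted.
It is a domain. For $\alpha,\beta\in H^*(Y)$, set
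\begin{equation}
\label{product}
\alpha\star\beta=\sum_{\substack{d\text{ contracted}\\ l\geq0}}\frac{Q^d}{l!}\,
\ev_{0*}\Big(\ev_1^*\alpha\cdot\ev_2^*\beta\cdot\prod_{j=3}^{l+2}\ev_j^*\tau\cap[\overline M_{0,l+3}(Y,d)]^{\mathrm{vir}}\Big).
\end{equation}
The contracted classes are the effective classes on which the pull-back of an ample class of $X$ vanishes.
Hence \eqref{product} is obtained from the big quantum product by the ring homomorphism killing all other $Q^d$,
and it is associative and supercommutative.

For an algebraically closed field $K\supset R_Y$, we set $QH(Y/X)=(H^*(Y)\otimes K,\star)$.
This is a finite product of local algebras.
By the divisor equation,
\begin{equation}
\label{divisor}
\pi^*\chi\star\alpha=\pi^*\chi\cup\alpha\qquad\text{for }\chi\in H^2(X).
\end{equation}
For $\chi$ ample, $(\pi^*\chi)^n$ is a non-zero multiple of the point class.
Its annihilator is $H^{>0}(Y)\otimes K$, which is therefore a maximal ideal.

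\begin{definition}
The \emph{principal factor} $QH^\circ(Y/X)$ is the local factor of $QH(Y/X)$ at $H^{>0}(Y)\otimes K$.
Equivalently, it is the only local factor not killed by $(\pi^*\chi)^n$ for $\chi$ ample.
\end{definition}

The definition commutes with extension of $K$.
It applies equally to the \emph{small} product, obtained by setting $\tau=0$.

\subsection{Blow-ups}
Let $\varphi:\widetilde Y\to Y$ be the blow-up along a smooth subvariety $\iota:Z\to Y$ of codimension $r\geq2$, with exceptional divisor $E$.
Let $R'=\C(\!(q^{-1/(2r-2)})\!)[[Q,\tilde\tau]]$, completed in the graded sense with $\deg q=2r-2$.
Here $Q$ is the full Novikov variable of $Y$, and $\tilde\tau\in H^*(\widetilde Y)$.
The Novikov rings of $\widetilde Y$ and $Z$ map to $R'$ by sending the monomial of a class $d$ to
\[
Q^{\varphi_*d}q^{-E\cdot d}\qquad\text{and}\qquad Q^{\iota_*d}q^{-c_1(N_{Z/Y})\cdot d/(r-1)}
\]
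respectively.
For $\chi\in H^2(Y)$, let $\partial_\chi$ be the derivation with $\partial_\chi Q^d=(\chi\cdot d)Q^d$.

\begin{theorem}
\label{thm:blowup}
{\rm (\cite[Thm 5.18, Cor 1.2]{Ir23})}
There is a parity-preserving formal change of variables $\tilde\tau\mapsto(\tau,\varsigma_1,\dots,\varsigma_{r-1})$ over $R'$,
with $\tau|_{Q=\tilde\tau=0}=O(q^{-1})$, whose differential is an isomorphism of big quantum cohomology rings over $R'$,
\[
J:(H^*(\widetilde Y),\star_{\tilde\tau})\overset\sim\to(H^*(Y),\star_\tau)\times\prod_{j=1}^{r-1}(H^*(Z),\star_{\varsigma_j}).
\]
Moreover, $J(\varphi^*\chi)=(\chi+\partial_\chi\tau,\ (\iota^*\chi+\partial_\chi\varsigma_j)_j)$ for $\chi\in H^2(Y)$.
\end{theorem}

The last formula is the leading term of the compatibility of Iritani's isomorphism with the quantum connection in the direction $\partial_\chi$.

\begin{proposition}
\label{prop:invariance}
The principal factors of any two resolutions of $X$ are isomorphic as $\Sym H^2(X)$-algebras over a common extension of their coefficient fields.
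\end{proposition}
\begin{proof}
By weak factorization \cite[Thm 0.1.1]{AKMW}, two resolutions are joined by blow-ups and blow-downs with smooth centers,
through smooth projective varieties each of which maps to one of the two.
These are all resolutions of $X$, so it suffices to compare $Y$ with $\widetilde Y$.

Let $R''$ be obtained from $R'$ by killing the odd variables and the $Q^d$ with $d$ not contracted.
It is a domain containing $R_{\widetilde Y}$.
Since $\tau|_{Q=\tilde\tau=0}=O(q^{-1})$, the substitution $f(Q,\tau)\mapsto f(Q,\tau(\tilde\tau))$ defines a map $R_Y\to R''$.
We claim that it is injective.
Since $J$ is invertible, the chain rule shows that the kernel is stable under each $\partial/\partial\tau^j$.
Suppose $\sum Q^df_d(\tau)\neq0$ lies in the kernel, and choose $d$ of least degree, for an ample class on $Y$, with $f_d\neq0$.
After differentiating, we may assume that $f_d(0)\neq0$.
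The coefficient of $Q^d$ in the image, at $\tilde\tau=0$, is then $f_d(0)+O(q^{-1})\neq0$, a contradiction.

Over an algebraic closure of the fraction field of $R''$, the map $J$ thus identifies $QH(\widetilde Y/X)$ with the product of $QH(Y/X)$ and $r-1$ rings built on $H^*(Z)$.
For $\chi$ pulled back from $X$, the derivation $\partial_\chi$ induces zero on $R''$.
So $J$ is $\Sym H^2(X)$-linear, where $H^2(X)$ acts everywhere by cup product.
Since $\dim Z<n$, the $n$-th power of an ample class of $X$ kills the factors built on $H^*(Z)$.
Hence $J$ matches the principal factors.
\end{proof}

\section{The Conormal Varieties along a Transversal Slice}
\label{sec:slice}
In this section, we express the multiplicities along one conormal variety through an explicit complete intersection.

We may assume that $G$ is adjoint, so that $\check G$ is simply connected.
Let $T=B\cap B^-$, let $U,U^-$ be the unipotent radicals of $B,B^-$, and write $\g=\n^-\oplus\ft\oplus\n$ and $\bo=\ft\oplus\n$.
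We denote the simple roots, simple coroots, and fundamental coweights by $\alpha_i,\alpha_i^\vee,\omega_i^\vee$,
and the sum of the positive roots by $\nu$.
We fix root homomorphisms $\varphi_i:SL_2\to G$, with Chevalley generators $e_i,f_i$,
and set $x_i^+(t)=\exp(te_i)$, $x_i^-(t)=\exp(tf_i)$, and $\dot s_i=\varphi_i\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$.

\subsection{Standard sheaves}
Let $C^x=B^-xB/B$, and let $\Delta_x$ be the extension by zero of the constant perverse sheaf on $C^x$.
Let $\mu(x,w)$ be the multiplicity of $N^*\Fl^w$ in $CC(\Delta_x)$.
By \cite{KL80b} and the inversion formula \cite[Thm 3.1]{KL79},
the multiplicity of $IC(\Fl^u)$ in $\Delta_x$ is the value $P_{x,u}(1)$ of the Kazhdan--Lusztig polynomial. Hence
\begin{equation}
\label{muPM}
\mu(x,w)=\sum_uP_{x,u}(1)\,m(u,w).
\end{equation}
The multiplicities can be computed after pulling back to $G$.
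The transpose anti-automorphism of $G$ sends $B^-xB$ to $B^-x^{-1}B$, and so
\begin{equation}
\label{inverse}
\mu(x^{-1},w^{-1})=\mu(x,w).
\end{equation}

\subsection{The twisted cotangent bundle}
Let $N=\dim\Fl$. We view $\nu$ as a functional on $\bo$ vanishing on $\n$, and set
\[
\mathcal T=\set{(gB,\xi,\hbar)\in\Fl\times\g^*\times\mathbb A^1}{(\xi\circ\Ad g)|_{\bo}=\hbar\nu}.
\]
This is smooth over $\mathbb A^1$. Its fibre at $\hbar=0$ is $T^*\Fl$, and the other fibres are regular semisimple coadjoint orbits.
Let $V\subset\mathcal T$ be the subscheme defined by the $N$ equations $\xi|_{\n^-}=0$.

\begin{lemma}
\label{lem:V}
The scheme $V$ is Cohen--Macaulay of dimension $N+1$, and is smooth where $\hbar\neq0$.
Its irreducible components $V_x$ are indexed by $x\in W$.
We have $\xi|_\ft=\hbar\,x\nu$ on $V_x$, and the divisor of $\hbar$ on $V_x$ is $CC(\Delta_x)$.
\end{lemma}
\begin{proof}
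The fibre of $V$ over $xB$ is a vector space of dimension $\ell(x)+1$, on which $\xi|_\ft=\hbar\,x\nu$.
Translating by $U^-$, we see that the part of $V$ over $C^x$ is a vector bundle of total dimension $N+1$, satisfying the same equation.
Let $V_x$ be its closure.
It follows that $V$ is a complete intersection in $\mathcal T$ with components $V_x$.
The group $U^-$ acts freely on a regular semisimple coadjoint orbit, so its moment map $\xi\mapsto\xi|_{\n^-}$ is a submersion there.
This gives the smoothness.

Let $F_x(g)$ be the matrix coefficient from the highest weight vector to the vector of weight $x\nu$, in the representation of highest weight $\nu$.
Its zero set in $\Fl^x$ is $\Fl^x\setminus C^x$.
For $g\in B^-xB$, the right trivialization of $\hbar\,d\log F_x$ at $g$ is a point of $V$ over $(gB,\hbar)$.
A local section of $G\to\Fl$ turns $F_x$ into a function $f$, and identifies $\mathcal T$ locally with $T^*\Fl\times\mathbb A^1$.
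The fibre of $V_x$ at $\hbar\neq0$ then becomes $N^*C^x+\hbar\,d\log f$.
By Ginzburg's theorem \cite[Thm 3.2]{Gi}, the limit of these cycles at $\hbar=0$ is the characteristic cycle of the $*$-extension of the constant perverse sheaf on $C^x$.
By Verdier duality, this equals $CC(\Delta_x)$.
\end{proof}

\subsection{Equations on the slice}
\label{sec:equations}
From now on, we fix a reduced word $w=s_{i_1}\cdots s_{i_n}$.
We call an index $k$ \emph{final} if $i_j\neq i_k$ for all $j>k$.
We introduce variables $a_k,z_k$ for $1\leq k\leq n$, and $y_I$ for $I\subset\{1,\dots,n\}$.
Write $a^I=\prod_{k\in I}a_k$, and set
\[
\Phi=\sum_ka_k+\sum_Iy_Ia^I,\qquad c_k=\frac{\partial\Phi}{\partial a_k}.
\]
Inserting coweights between the factors, as in \cite{FG}, we define
\[
p_k=x^+_{i_k}(a_k)\dot s_{i_k},\qquad h_k=\omega_{i_k}^\vee(z_k)^{-1},\qquad g=h_np_n\cdots h_1p_1.
\]
For invertible $z_k$, the map $a\mapsto gB$ is an isomorphism onto the cell $Bw^{-1}B/B$.
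This cell is transversal to $C^{w^{-1}}$, which it meets at $a=0$.

Given $\xi\in\g^*$, set $\xi_n=\xi$, $\xi_k'=\xi_k\circ\Ad h_k$, and $\xi_{k-1}=\xi_k'\circ\Ad p_k$.
Observe that $\xi_0=\xi\circ\Ad g$, and that $\xi_k'(e_{i_k})=\xi(\frac{\partial g}{\partial a_k}g^{-1})$.
For $\eta\in(\n^-)^*$, consider the following equations in $(a,\xi)$:
\begin{equation}
\label{system}
\xi_0|_{\bo}=\hbar\nu,\qquad\xi_n|_{\n^-}=\eta,\qquad\xi_k'(e_{i_k})=c_k\quad(1\leq k\leq n).
\end{equation}

We eliminate $\xi$ as follows.
Fix $k$, and write $i=i_k$.
The operator $\Ad p_k$ preserves the span $\n_i$ of the positive root spaces other than $\C e_i$, and the opposite space $\n_i^-$.
Further, for $H\in\ft$,
\begin{align*}
\Ad p_k(f_i)&=-e_i,\qquad\qquad \Ad p_k(H)=s_iH+a_k\alpha_i(H)e_i,\\
\Ad p_k(e_i)&=a_k^2e_i-a_k\alpha_i^\vee-f_i.
\end{align*}
Let $\lambda_k=\xi_k|_\ft=\xi_k'|_\ft$.
Given $\xi_k'(e_i)=c_k$, the relation $\xi_{k-1}=\xi_k'\circ\Ad p_k$ is equivalent to its restrictions to $\n_i$ and $\n_i^-$, together with $\xi_{k-1}(f_i)=-c_k$ and
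\begin{align}
\label{lambda}
&\lambda_k=s_i\lambda_{k-1}+a_kc_k\alpha_i,\\
\label{relation}
&a_k\big(a_kc_k-\lambda_{k-1}(\alpha_i^\vee)\big)+\xi_{k-1}(e_i)+\xi_k'(f_i)=0.
\end{align}
The equations other than \eqref{relation} are recursive definitions.
They give the restrictions of $\xi_k,\xi_k'$ to $\bo$ by increasing induction on $k$, and the restrictions to $\n^-$ by decreasing induction.
Only $\Ad h_k^{-1}|_\n$ and $\Ad h_k|_{\n^-}$ are used, and these are polynomial in $z_k$.
The left side of \eqref{relation} thus becomes a polynomial $r_k^\eta\in\C[\hbar,a,z,y]$, depending polynomially on $\eta$.
For invertible $z_k$, the projection $(a,\xi)\mapsto a$ identifies the scheme \eqref{system} with the scheme $r_1^\eta=\cdots=r_n^\eta=0$.
We keep the notation $\lambda_k$ for the $\ft^*$-valued polynomials given by \eqref{lambda} and $\lambda_0=\hbar\nu$.

Let $\psi:U^-\to\C$ be the character with $\psi(x_i^-(t))=t$ if $i$ occurs in our word, and $\psi(x_i^-(t))=0$ otherwise.
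We write $r_k$ for $r_k^\eta$ with $\eta=-d\psi$.

\begin{lemma}
\label{lem:relations}
\begin{enumerate}
\item We have $r_k\equiv a_k(a_k-\lambda_{k-1}(\alpha_{i_k}^\vee))$ modulo $(z,y)$.
\item Setting the final $z_j$ to $0$ in $r_k$ gives the same polynomial as setting them to $1$ in $r_k^0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $\xi_k'(f_{i_k})=z_k\xi_k(f_{i_k})$.
If $\xi_{j-1}|_\n\equiv0$ modulo $(z)$, then $\xi_j'$ vanishes on $\n_{i_j}$ modulo $(z)$, while $\xi_j(e_{i_j})=z_jc_j$.
By induction, $\xi_j|_\n\equiv0$ for all $j$. This proves (1).

If $j$ is final and $k>j$, then $h_j$ commutes with $p_k$ and fixes $e_{i_k},f_{i_k}$.
Moving $h_j$ to the left end of $g$ and absorbing it into $\xi$ therefore changes no term of \eqref{relation}.
It replaces $z_j$ by $1$, and $\eta$ by $\eta\circ\Ad h_j$.
After doing this for all final $j$, the functional $-d\psi$ has become the one with value $-z_j$ on $f_{i_j}$, and $0$ on all other root vectors.
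Setting these $z_j$ to $0$ gives (2).
\end{proof}

\subsection{The local ring at the center}
\label{sec:center}
Let $K$ be an algebraically closed field containing the power series ring over $\C$ in the non-final $z_k$, and possibly some further variables.
We set the final $z_k$ to $0$, and specialize each $y_I$ to a power series without constant term. Let
\[
\cO=K[[\hbar,a]]/(r_1,\dots,r_n).
\]

\begin{proposition}
\label{prop:local}
The ring $\cO$ is finite and free over $K[[\hbar]]$.
We have $\cO[\hbar^{-1}]=\prod_{x\in W}\cO_x$, where $\lambda_n=\hbar\,x^{-1}\nu$ on $\cO_x$, and $\dim_{K(\!(\hbar)\!)}\cO_x=\mu(x,w)$.
\end{proposition}
\begin{proof}
By \cref{lem:relations}(2), we may use the system \eqref{system} with $\eta=0$ and with the final $z_k$ equal to $1$.
Its first two conditions say that $(gB,\xi,\hbar)\in V$.
So $\cO$ is a completed local ring of the subscheme of $V_K$ cut out by $N$ equations:
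$N-n$ local equations of the slice $Bw^{-1}B/B$, and the $n$ equations $\xi(\frac{\partial g}{\partial a_k}g^{-1})=c_k$.
At $\hbar=0$, these equations cut the conormal bundle $N^*C^{w^{-1}}$ transversally in a single point $(w^{-1}B,\xi^\circ)$.
This is the point at which we complete.

We claim that this point lies on no other $N^*\Fl^x$.
The other conormal varieties meet the fibre of $N^*C^{w^{-1}}$ in a proper closed $T$-stable subset defined over $\C$.
Replacing the final $z_k=1$ by new indeterminates only translates $\xi^\circ$ by an element of $T$.
After doing so, the coordinates of $\xi^\circ$ with respect to suitable root vectors are
\[
(1+y_{\{k\}})\cdot z_k\cdot(\text{a Laurent monomial in }z_{k+1},\dots,z_n),\qquad 1\leq k\leq n.
\]
Their logarithmic Jacobian with respect to $z$ is unitriangular at the origin.
So they are algebraically independent over $\C$, and the claim follows.

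Consequently, $\hbar$ and the $N$ equations form a system of parameters in the local ring of $V_K$, which is Cohen--Macaulay by \cref{lem:V}.
Hence $\cO$ is finite and free over $K[[\hbar]]$.
The components of $V$ are smooth and disjoint where $\hbar\neq0$.
Let $\cO_x$ be the factor of $\cO[\hbar^{-1}]$ coming from $V_{x^{-1}}$.
Its dimension is the multiplicity of our system of parameters on $V_{x^{-1}}$, computed by cutting with $\hbar$ last.
Cutting with $\hbar$ first, and using \cref{lem:V}, the claim, and transversality, we find that this multiplicity is $\mu(x^{-1},w^{-1})$.
We conclude by \eqref{inverse}.
\end{proof}

\section{The Quantum Cohomology of a Bott--Samelson Variety}
\label{sec:mirror}
In this section, we show that the polynomials $r_k$ present the big equivariant quantum cohomology of a Bott--Samelson variety of $\check G$.
Here all curves are counted.

\subsection{Bott--Samelson varieties and their toric degeneration}
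The weights of $\check G$ are the coweights of $G$, so that $S=\Sym\ft$, and $\nu$ is a regular dominant cocharacter of $\check G$.
Let $\check P_i\supset\check B$ be the minimal parabolic subgroups.
The family of automorphisms $\gamma_c(b)=\nu(c)b\nu(c)^{-1}$ of $\check B$ extends to $c=0$ as the projection onto the maximal torus.
Let $Y_c$ be the quotient of $\check P_{i_1}\times\cdots\times\check P_{i_n}$ by the $\check B^n$-action
\[
(q_1,\dots,q_n)\mapsto(q_1b_1,\ \gamma_c(b_1)^{-1}q_2b_2,\ \dots,\ \gamma_c(b_{n-1})^{-1}q_nb_n).
\]
The $Y_c$ are the fibres of an iterated $\mathbb P^1$-bundle over $\mathbb A^1$, on which $\C^*$ acts fibrewise through $\nu$ on the first factor.
The fibre $Y=Y_1$ is the Bott--Samelson resolution $\pi:Y\to X_w$, and $Y_0$ is a toric variety \cite{GK,Pa}.
By deformation invariance, $Y$ and $Y_0$ have the same equivariant cohomology $\mathbf H=H^*_{\C^*}(Y)$ and the same equivariant Gromov--Witten invariants.
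The $\C^*$-action has $2^n$ fixed points.

Let $\sigma_k(\chi)\in\mathbf H$ be the first Chern class of the line bundle whose sections are the functions that scale by $\chi(b_k)$.
For $k=0$, the left action plays the role of $b_0$, and we choose the equivariant parameter $\hbar$ so that $\sigma_0=\hbar\nu$.
The toric divisors $E_k$ and $D_k$ of $Y_0$ are the zero loci of the components of weight $\omega_{i_k}^\vee$ and $s_{i_k}\omega_{i_k}^\vee$
of the image under $q_k$ of a highest weight vector of weight $\omega_{i_k}^\vee$.
The other fundamental weights extend to characters of $\check P_{i_k}$. Hence
\begin{equation}
\label{classes}
\sigma_k=\sigma_{k-1}+E_k\alpha_{i_k},\qquad D_k=E_k+\sigma_{k-1}(\alpha_{i_k}^\vee),\qquad D_kE_k=0.
\end{equation}
The monomials $D^I=\prod_{k\in I}D_k$ form a $\C[\hbar]$-basis of $\mathbf H$. The classes
\[
L_k=(\sigma_k-\sigma_0)(\omega_{i_k}^\vee)=\sum_{j\leq k,\ i_j=i_k}E_j
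\]
give a basis of $H^2(Y,\mathbb Z)$.
They are nef on $Y$, being pulled back from $\check G/\check B$ along $q\mapsto q_1\cdots q_k\check B$.
We write the Novikov monomial of a class $d$ as $z^d=\prod z_k^{L_k\cdot d}$.
Then the big equivariant quantum product $\star_\tau$ is defined over $\C[\hbar][[z,\tau]]$.

Non-equivariantly, $\pi^*\omega_i^\vee$ is $L_k$ for the final $k$ with $i_k=i$, and is $0$ if $i$ does not occur.
So \emph{the relative quantum product is obtained by setting the final $z_k$ to $0$}.

\subsection{The toric mirror theorem}
Let $A_{jk}=\alpha_{i_k}(\alpha_{i_j}^\vee)$.
By \eqref{classes}, the ray of $D_k$ in the fan of $Y_0$ is the standard basis vector $\epsilon_k$, and that of $E_k$ is $-\epsilon_k-\sum_{j>k}A_{jk}\epsilon_j$.
The corresponding terms of Givental's mirror potential are the coordinate $v_k$ and the monomial
\begin{equation}
\label{tk}
t_k=v_k^{-1}\prod_{j>k}v_j^{-A_{jk}}\prod_{j\geq k,\ i_j=i_k}z_j.
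\end{equation}
We call a monomial in the $v_k,t_k$, with non-negative exponents, \emph{standard} if it involves at most one of $v_k,t_k$ for each $k$.
The standard monomials correspond bijectively to the points of the lattice $\mathbb Z^n$.

The variety $Y_0$ may have more effective classes than $Y$, so we enlarge the coefficient ring.
For a positive integer $M$, define variables $\zeta_k$ by $z_k=\zeta_kz_{k+1}^M$, where $z_{n+1}=1$.
Let $R$ be the $\C[\zeta]$-span of the standard monomials.
A Laurent monomial $b$ in the $z_j,v_j$ with $j>k$ is the product of a standard monomial and a Laurent monomial in $z_{k+1},\dots,z_n$. Hence
\begin{equation}
\label{small}
z_kb\in\zeta_kR\qquad\text{for all sufficiently large }M.
\end{equation}
This applies to $v_kt_k$, which equals $z^{d_k}$ times a standard monomial for some class $d_k$.
The $d_k$ are the primitive relations of the fan, and these generate the cone of curves of $Y_0$.
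So for large $M$, each non-zero effective class of $Y_0$ gives a non-constant monomial in $\C[\zeta]$.
Then $R$ is a ring, namely the base change to $\C[\zeta]$ of the ring $\C[\mathbb O_+]$ of \cite{CCIT}.

\begin{theorem}
\label{thm:toric}
{\rm (\cite[Thms 4.28, 5.13]{CCIT}, see also \cite[Thm 3.21]{Ir17})}
Let $M$ be large, let $F_1\in(\zeta,y)R[y]$, and set
\[
F=\sum_k(v_k+t_k)+F_1-\hbar\sum_k\nu(\alpha_{i_k}^\vee)\log v_k.
\]
There exist $\tau\in(\zeta,y)\mathbf H[[\zeta,y]]$ and a homomorphism of $\C[\hbar,\zeta,y]$-algebras
$\Theta:R[\hbar,y]\to(\mathbf H[[\zeta,y]],\star_\tau)$, with $\Theta(v_k)\equiv D_k$ modulo $(\zeta,y)$, such that
\[
\Theta\Big(v_k\frac{\partial F}{\partial v_k}\Big)=0,\qquad
\Theta\Big(\frac{\partial F}{\partial y_I}\Big)=\frac{\partial\tau}{\partial y_I},\qquad
\Theta\Big(z_k\frac{\partial F}{\partial z_k}\Big)=L_k+z_k\frac{\partial\tau}{\partial z_k}.
\]
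\end{theorem}

In \cite{CCIT}, the coefficients of finitely many standard monomials are independent parameters, and the full torus of $Y_0$ acts.
The Gauss--Manin connection is identified there with the quantum connection, and hence the Jacobian ring with quantum cohomology.
The form above results from substituting the coefficients of $F_1$ for the parameters, restricting to $\C^*$, and applying the chain rule.

\subsection{The superpotential}
We now bring the element $g$ of \cref{sec:equations} into Gauss form.

\begin{lemma}
\label{lem:gauss}
There are $b_k\in\C[z_j,v_j^{\pm1}:j>k]$ such that, after substituting $a_k=v_k+z_kb_k$, we have
\[
g\in x_{i_n}^-(t_n)\cdots x_{i_1}^-(t_1)\cdot\prod_kh_k\alpha_{i_k}^\vee(v_k)\cdot U.
\]
\end{lemma}
\begin{proof}
Let $T_k=\prod_{j\geq k}h_j\alpha_{i_j}^\vee(v_j)$. We show by decreasing induction that
\[
h_np_n\cdots h_kp_k=x_{i_n}^-(t_n)\cdots x_{i_k}^-(t_k)\,T_k\,u_k,
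\]
where $u_k\in U$ is defined over $\C[z_j,v_j^{\pm1}:j\geq k]$, starting from $u_{n+1}=1$.
Write $i=i_k$, and let $-b_k$ be the $\alpha_i$-coordinate of $u_{k+1}$.
The element $u'=h_k^{-1}u_{k+1}h_k$ has $\alpha_i$-coordinate $-z_kb_k$.
So $u'x_i^+(a_k)=x_i^+(v_k)u''$ with $u''\in\exp(\n_i)$, and $\dot s_i^{-1}u''\dot s_i\in U$.
Now use the identity
\[
x_i^+(v)\dot s_i=x_i^-(v^{-1})\,\alpha_i^\vee(v)\,x_i^+(-v^{-1}).
\]
Moving $x_i^-(v_k^{-1})$ to the left of $T_{k+1}h_k$ multiplies its argument by $\alpha_i(T_{k+1}h_k)^{-1}$, which gives $t_k$ by \eqref{tk}.
\end{proof}

With this substitution, our superpotential is
\begin{equation}
\label{potential}
F=\Phi(a)+\sum_kt_k-\hbar\sum_k\nu(\alpha_{i_k}^\vee)\log v_k.
\end{equation}
By \eqref{small}, we can fix $M$ so large that $a_k\equiv v_k$ modulo $(\zeta)R$ for all $k$.
Then \cref{thm:toric} applies to $F$.

\begin{lemma}
\label{lem:critical}
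In the quotient of $\C[\hbar,y,z^{\pm1},v^{\pm1}]$ by the $\partial F/\partial v_k$, we have
\[
r_k=0,\qquad\frac{\partial F}{\partial y_I}=a^I,\qquad z_k\frac{\partial F}{\partial z_k}=(\lambda_k-\lambda_0)(\omega_{i_k}^\vee).
\]
\end{lemma}
\begin{proof}
The map $v\mapsto a$ has unitriangular Jacobian.
So we may use $a$ as local coordinates, and in the quotient, derivatives at fixed $a$ agree with derivatives at fixed $v$.
This gives the second formula.

On the big cell, write an element as $u^-tu\in U^-TU$, and consider the one-form $\theta=d\psi(u^-)-\hbar\,d\log\nu(t)$.
Define $\xi\in\g^*$ by $\xi(X)=-\theta_g(Xg)$, so that $\xi_0(X)=-\theta_g(gX)$.
Then $\xi_n|_{\n^-}=-d\psi$ and $\xi_0|_\bo=\hbar\nu$.
By \cref{lem:gauss}, at fixed $\hbar$ and $y$,
\[
dF=d\Phi+g^*\theta-\hbar\sum_k\nu(\omega_{i_k}^\vee)\,d\log z_k.
\]
Differentiating the product defining $g$, we obtain
\[
\frac{\partial F}{\partial a_k}=c_k-\xi_k'(e_{i_k}),\qquad z_k\frac{\partial F}{\partial z_k}=\xi_k(\omega_{i_k}^\vee)-\hbar\nu(\omega_{i_k}^\vee).
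\]
Hence $(a,\xi)$ solves \eqref{system} with $\eta=-d\psi$ over the quotient ring.
It follows that $r_k=0$ and $\xi_k|_\ft=\lambda_k$ there.
\end{proof}

\subsection{The mirror isomorphism}
Over $\C[[\zeta]]$, the final $z_k$ cannot be set to $0$ independently of the others.
We therefore descend to the ring $\Lambda=\C[\hbar][[z,y]]$. Let
\[
\cA=\C[\hbar,a][[z,y]]/(r_1,\dots,r_n).
\]

\begin{theorem}
\label{thm:mirror}
There exist $\tau\in(z,y)\mathbf H[[z,y]]$ and an isomorphism of $\Lambda$-algebras $\Theta:\cA\to(\mathbf H[[z,y]],\star_\tau)$ such that
\[
\frac{\partial\tau}{\partial y_I}\equiv D^I\mod(z,y),\qquad
\Theta(\lambda_k(\omega_{i_k}^\vee))=\sigma_k(\omega_{i_k}^\vee)+z_k\frac{\partial\tau}{\partial z_k}.
\]
\end{theorem}
\begin{proof}
Apply \cref{thm:toric} to \eqref{potential}.
By \cref{lem:critical}, $\Theta(r_k)$ is killed by a monomial in $\zeta$, and hence is zero.
We obtain a continuous homomorphism $\Theta:\cA\to(\mathbf H[[\zeta,y]],\star_\tau)$,
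which satisfies both displayed formulas over the larger ring.
By \cref{lem:relations}(1), $r_k$ is congruent modulo $(z,y)$ to a monic quadratic in $a_k$ with coefficients in $\C[\hbar,a_1,\dots,a_{k-1}]$.
By completeness, the $a^I$ span $\cA$ over $\Lambda$.
Their images reduce to the basis $D^I$.
So the $a^I$ form a $\Lambda$-basis of $\cA$, and $\Theta$ induces an isomorphism $\cA/(z,y)\cong\mathbf H$.
It remains to show that $\tau$ and $\Theta(\cA)$ involve only monomials in $z$ and $y$ with non-negative exponents.

We may check this after inverting $\hbar$ in the coefficients.
The ring $\mathbf H[\hbar^{-1}]$ is a product of copies of $\C[\hbar^{\pm1}]$, indexed by the fixed points $p\in Y$.
Idempotents lift uniquely, so $\cA$ becomes a product of copies of $\C[\hbar^{\pm1}][[z,y]]$.
In the same way, the big quantum product has idempotents
\[
\varepsilon_p(z,\tau)\in\mathbf H[\hbar^{-1}][[z,\tau]],
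\]
and $\Theta$ sends the $p$-th idempotent of $\cA$ to $\varepsilon_p(z,\tau)$.
At $z=0$, the product is the cup product for every $\tau$. Hence $\varepsilon_p(0,\tau)$ does not depend on $\tau$.

Grade by total degree in $(\zeta,y)$.
The Euler derivation is $\delta=\sum N_kz_k\partial_{z_k}+\sum y_I\partial_{y_I}$, where $N_k=\deg z_k>0$.
By \cref{lem:critical}, $\delta F$ is represented by an element of $\cA$; let $F_p\in\C[\hbar^{\pm1}][[z,y]]$ be its components.
\Cref{thm:toric} gives
\[
\delta\tau=-\sum_kN_kL_k+\sum_pF_p\,\varepsilon_p(z,\tau).
\]
Let $\tau_l$ be the part of $\tau$ of degree $l\geq1$.
In degree $l$, the left side is $l\tau_l$.
Every term on the right that involves $\tau$ is divisible by some $z_k$.
So in degree $l$, the right side is a polynomial in $z$, $y$, and the coordinates of $\tau_1,\dots,\tau_{l-1}$.
By induction, each $\tau_l$ is a polynomial in $z,y$.
Thus $\tau$ is a power series in $z,y$, and so are the $\varepsilon_p(z,\tau)$ and all elements of $\Theta(\cA)$.
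\end{proof}

\section{The Characteristic Cycle of a Schubert Variety}
\label{sec:cycles}
In this section, we combine \cref{prop:local,thm:mirror} to prove the results stated in the introduction.

\subsection{Soergel modules}
\label{sec:soergel}
By \cite{So}, $\operatorname{Hom}_S(IH^*(X_u),IH^*(X_x))$ is the graded space $\operatorname{Ext}^*(IC(X_u),IC(X_x))$.
Apart from the scalars when $u=x$, it lies in positive degrees.
So the ungraded modules $IH^*(X_u)\otimes K$ have local endomorphism rings and are pairwise non-isomorphic, for any field $K\supset\C$.

Let $\mathbf B_u=IH^*_{\C^*}(X_u)\otimes_{\C[\hbar]}K[[\hbar]]$, with $S$ acting by equivariant Chern classes.
It is free over $K[[\hbar]]$, and $\mathbf B_u/\hbar=IH^*(X_u)\otimes K$. Hence it is indecomposable.
The Chern class of $\chi\in\ft$ restricts to $\hbar(x^{-1}\nu)(\chi)$ at the fixed point $x\check B$, and these characters are distinct.
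By localization and \cite{KL80b}, the eigenspace of $\mathbf B_u[\hbar^{-1}]$ for $\hbar\,x^{-1}\nu$ has dimension $P_{x,u}(1)$.
Finally, by the equivariant decomposition theorem \cite{BL}, $\mathbf H\otimes_{\C[\hbar]}K[[\hbar]]$ is a direct sum of modules $\mathbf B_u$.

\subsection{The multiplicity formula}

\begin{theorem}
\label{thm:BS}
Let $Y\to X_w$ be a Bott--Samelson resolution.
For both the big and the small relative quantum product, the principal factor is isomorphic to $\bigoplus_uIH^*(X_u)^{\oplus m(u,w)}\otimes K$ as an $S\otimes K$-module.
\end{theorem}
\begin{proof}
Set the final $z_k$ to $0$ in \cref{thm:mirror}.
The product becomes the relative one, and
\[
\Theta(\lambda_n(\chi))=\sigma_n(\chi)\qquad\text{for all }\chi\in\ft.
\]
Indeed, for $\chi=\omega_i^\vee$, we may replace $n$ on both sides by the final $k$ with $i_k=i$, or by $0$ if there is none.
The class $\sigma_n(\chi)$ is pulled back along $\pi$, so it acts by cup product, by the equivariant divisor equation.
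Thus $\Theta$ is $S$-linear when $S$ acts on $\cA$ through $\lambda_n$.

At $\hbar=0$, the map $(z,y)\mapsto(z,\tau)$ is a formal isomorphism, since the $D^I$ form a basis.
So the generic $\tau$ corresponds to the generic $y$, and $\tau=0$ corresponds to a power series $y=y(z)$ without constant term.
Choose $y$ in one of these two ways, and take $K$ as in \cref{sec:center}.
Enlarging $K$ is harmless, because finite-dimensional modules that become isomorphic over a field extension are isomorphic.

The algebra $\cA_K=\cA\otimes_\Lambda K[[\hbar]]$ is finite over $K[[\hbar]]$, so it is the product of its completions at its maximal ideals.
Its completion at $(\hbar,a)$ is $\cO$, as one sees modulo each power of this ideal.
Hence $\cO$ is a direct summand of the module $\mathbf H\otimes_{\C[\hbar]}K[[\hbar]]$.
By the Krull--Schmidt theorem, $\cO\cong\bigoplus_u\mathbf B_u^{\oplus m_u}$ for some integers $m_u$.
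Comparing eigenspaces by means of \cref{prop:local} and \eqref{muPM}, we get
\[
\sum_uP_{x,u}(1)\,m_u=\mu(x,w)=\sum_uP_{x,u}(1)\,m(u,w)\qquad\text{for all }x\in W.
\]
The matrix $(P_{x,u}(1))$ is unitriangular, so $m_u=m(u,w)$.

Now $\cO/\hbar$ is a local factor of the relative quantum cohomology $\cA_K/\hbar$.
Since $m(w,w)=1$, it contains $IH^*(X_w)\otimes K$, which is not killed by the $n$-th power of an ample class.
So it is the principal factor.
\end{proof}

The proof identifies the principal factor with the complete intersection $K[[a]]/(r_1,\dots,r_n)$, taken at $\hbar=0$ with the final $z_k$ equal to $0$.

\begin{theorem}
\label{thm:main}
For every resolution $Y\to X_w$, we have $QH^\circ(Y/X_w)\cong\bigoplus_uIH^*(X_u)^{\oplus m(u,w)}\otimes K$ as $S\otimes K$-modules.
\end{theorem}
\begin{proof}
By \cref{prop:invariance,thm:BS}, this holds over an extension of $K$, and hence over $K$.
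\end{proof}

The following proposition completes the proof of \cref{introBS}.

\begin{proposition}
\label{prop:kernel}
For a Bott--Samelson resolution, the principal factor of the small relative quantum cohomology is the generalized kernel of $\kappa=c_1(Y)\star$.
\end{proposition}
\begin{proof}
The operator $\kappa$ and all the operators $\kappa_k=L_k\star$ are nilpotent on the principal factor.
The $L_k$ generate $H^*(Y)$, so they generate the quantum ring by Nakayama's lemma.
It therefore suffices to show that every $\kappa_k$ is nilpotent on any local factor on which $\kappa$ is nilpotent.
For $k$ final, this follows from \eqref{divisor}.

For $k$ not final, extend $\partial=z_k\partial_{z_k}$ to a derivation of $K$.
By the divisor equation, the coefficient of $z^d$, $d\neq0$, in quantum multiplication by a divisor $L$ is $(L\cdot d)\,\Gamma_d$,
where the operator $\Gamma_d$ is independent of $L$ and raises complex degree by $1-c_1(Y)\cdot d$.
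Let $\mathrm{Gr}$ be the operator acting by $j$ on $H^{2j}(Y)$. Then
\[
\partial\kappa=\kappa_k-[\mathrm{Gr},\kappa_k].
\]
Let $\varepsilon$ be the projection onto a local factor. It commutes with $\kappa$ and $\kappa_k$.
Hence $\tr(\varepsilon[\mathrm{Gr},\kappa_k])=0$.
Also $\tr((\partial\varepsilon)\kappa)=0$, since $\partial\varepsilon$ exchanges the image and the kernel of $\varepsilon$.
It follows that $\partial\tr(\varepsilon\kappa)=\tr(\varepsilon\kappa_k)$.
If $\kappa$ is nilpotent on the factor, the unique eigenvalue of $\kappa_k$ on it is therefore $0$.
\end{proof}

\subsection{Minimal models}
Let $\pi:Y\to X_w$ be any $\check B$-equivariant resolution.
The decomposition theorem writes $R\pi_*\C_Y$ as a sum of shifts of the $IC(X_u)$; let $d_u$ be the number of shifts of $IC(X_u)$.

\begin{theorem}
\label{thm:nef}
We have $m(u,w)\leq d_u$ for all $u$.
Suppose that $\Omega\subset X_w$ is a $\check B$-stable open set, and that $K_Y\cdot C\geq0$ for every curve $C$ contracted to a point of $\Omega$.
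Then $m(u,w)=d_u$ whenever $u\check B\in\Omega$.
\end{theorem}
\begin{proof}
Let $A'$ be the product of the non-principal factors of $QH(Y/X_w)$.
We have $H^*(Y)=\bigoplus_uIH^*(X_u)^{\oplus d_u}$.
By \cref{thm:main} and the Krull--Schmidt theorem, $m(u,w)\leq d_u$, and $IH^*(X_u)\otimes K$ occurs $d_u-m(u,w)$ times as a summand of $A'$.

Let $Y_\Omega=\pi^{-1}(\Omega)$, and let $\mathcal I$ be the kernel of $H^*(Y)\otimes K\to H^*(Y_\Omega)\otimes K$.
For a contracted class $d$, the open substack $\ev_0^{-1}(Y_\Omega)$ consists of the stable maps with image in $Y_\Omega$.
Proper push-forward commutes with restriction to open sets, so \eqref{product} shows that $\mathcal I$ is an ideal.
It also shows that only classes with $c_1(Y)\cdot d\leq0$ contribute to the product modulo $\mathcal I$.
The term of \eqref{product} with homogeneous insertions $\alpha,\beta,\phi_{j_1},\dots,\phi_{j_l}$ has degree
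\[
\deg\alpha+\deg\beta+\sum_{b=1}^l(\deg\phi_{j_b}-2)-2c_1(Y)\cdot d,
\]
and it vanishes if some $\phi_{j_b}$ has degree $0$.
Hence, modulo $\mathcal I$, the product $\alpha\star\beta$ lies in degrees at least $\deg\alpha+\deg\beta$.
So the ideal $H^{>0}(Y)\otimes K$ is nilpotent modulo $\mathcal I$.
It contains the unit of $A'$, and therefore $A'\subset\mathcal I$.

Suppose $d_u>m(u,w)$.
Then there is a split injection of $IH^*(X_u)\otimes K$ into $H^*(Y)\otimes K$ with image in $\mathcal I$.
By \cref{sec:soergel}, one of its components is an isomorphism onto one of the $d_u$ summands $IH^*(X_u)\otimes K$.
The decomposition comes from a decomposition of sheaves, so the projections onto its summands preserve $\mathcal I$.
Thus this summand lies in $\mathcal I$.
If $u\check B\in\Omega$, this is impossible, since the lowest degree class of $IH^*(X_u)$ has non-zero restriction to $X_u\cap\Omega$.
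\end{proof}

\begin{corollary}
\label{cor:hecke}
Suppose $w=s_{i_1}\cdots s_{i_n}$ is a reduced word such that
\[
\sum_{k<j<k'}\alpha_{i_k}(\alpha_{i_j}^\vee)\leq-2
\]
whenever $k<k'$ are consecutive occurrences of the same letter. Then, in $\mathbb Z[W]$,
\[
(1+s_{i_1})\cdots(1+s_{i_n})=\sum_um(u,w)\sum_xP_{x,u}(1)\,x.
\]
\end{corollary}
\begin{proof}
For the Bott--Samelson resolution, \eqref{classes} gives
\[
c_1(Y)=\sum_k(D_k+E_k)=\sum_k\Big(2+\sum_{j>k}A_{jk}\Big)E_k.
\]
We have $E_{k'}=L_{k'}-L_k$ for consecutive occurrences $k<k'$.
So the coefficient of a non-final $L_k$ in $c_1(Y)$ is $2+\sum_{k<j<k'}A_{jk}\leq0$.
The $L_k$ are nef, and the final ones vanish on contracted curves. Hence $K_Y$ is $\pi$-nef, and $m(u,w)=d_u$ by \cref{thm:nef}.
The coefficient of $x$ on both sides is now the Euler characteristic of $\pi^{-1}(x\check B)$.
\end{proof}

The hypothesis holds for every fully commutative element in a simply laced type.
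It also holds for every minimal coset representative $w$ of a cominuscule $G/P$.
Indeed, if $\omega^\vee$ is the corresponding minuscule coweight, then $\alpha_{i_k}(s_{i_{k+1}}\cdots s_{i_n}\omega^\vee)=1$ for all $k$, which forces each sum to be $-2$.
For such $w$, the variety $\Fl^w$ is the preimage of a Schubert variety in $G/P$.
So \cref{cor:hecke} computes all characteristic cycles of Schubert varieties in $G/P$.

\begin{corollary}
\label{cor:small}
If $X_w$ has a small resolution, then $m(u,w)=0$ for all $u\neq w$.
This is the case when $w$ is a covexillary permutation.
\end{corollary}
\begin{proof}
For a small resolution, $H^*(Y)=IH^*(X_w)$, so the first claim follows from \cref{thm:main}.

Let $w$ be covexillary, and let $G_w$ be the preimage of $X_w$ in the general linear group.
Singh \cite{Si} constructs an open embedding of $G_w$ in a Grassmannian Schubert variety, by sending a matrix to a translate of its graph.
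Under this embedding, left and right multiplication by triangular matrices extend to the Grassmannian, and preserve the partial flag defining the Schubert variety.
Zelevinsky's small resolution \cite{Ze} is equivariant for the stabilizer of this flag.
Its restriction to $G_w$ therefore descends to a small resolution of $X_w$.
\end{proof}

The variety $\Fl^w$ is a translate of $\overline{Bw_0wB/B}$, and $w$ avoids $3412$ if and only if $w_0w$ avoids $2143$.
This gives the statement in the introduction.

\begin{example}
Let $w=s_1s_2s_1$ and $d=-\alpha_1(\alpha_2^\vee)\geq1$.
The indices $2,3$ are final. At $\hbar=y=z_2=z_3=0$, the recursion of \cref{sec:equations} gives
\[
r_1=a_1^2\pm z_1a_2^d,\qquad r_2=a_2(a_2+da_1),
\]
and $r_3$ is a monic quadratic in $a_3$, congruent to $a_3^2$ modulo $(a_1,a_2)$.

If $d=1$, the local ring at the origin has length $6$.
The Bott--Samelson variety is then a blow-up of the smooth variety $X_w$, and the principal factor is $H^*(X_w)\otimes K$.

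If $d\geq2$, the length is $8$, and the Bott--Samelson variety is a relative minimal model.
Its cohomology is $IH^*(X_w)\oplus IH^*(X_{s_1})$, so $m(s_1,s_1s_2s_1)=1$.
In type $C_2$, this is the known reducible characteristic cycle of the singular Schubert divisor in the Lagrangian Grassmannian \cite{KT,BF}.
\end{example}

\end{document}
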